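\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{obs}{Observation}
\newcommand{\D}{\Delta}
\newcommand{\Dl}{\Delta_-}
\newcommand{\Du}{\Delta_+}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\widehat O}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\load}{\mathrm{load}}

\title{Skipping Scales for Subquadratic\\ Strongly Polynomial Minimum-Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an exact minimum-cost flow in an $m$-edge, $n$-vertex directed graph with arbitrary real costs, capacities and demands in $m^{15/8+o(1)}$ expected time. The best previous strongly polynomial bound was $O(m\log n\,(m+n\log n))$ (Orlin 1988). The fast algorithms based on interior point methods (Liu Sidford 2020, Chen Kyng Liu Peng Probst~Gutenberg Sachdeva 2022) depend on the magnitudes of the input numbers and had left that bound in place.

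Earlier strongly polynomial algorithms pay for a pass over the graph at each of up to $m$ numerical scales. We process about $q=m^{1/4}$ cost scales together, at an amortized price of about $\sqrt q$ passes. A random spanning tree reduces the task to an instance with $q$ nonzero costs. We show that the values of these costs matter at only $O(q^2)$ flow scales, and that the remaining scales can be crossed using ranks alone. The scales that matter are solved on small minors, or by guessing that randomly sampled vertices have equal potentials.
\end{abstract}

\section{Introduction}

This paper studies the \emph{minimum-cost flow} problem on a directed graph with $n$ vertices and $m$ edges whose costs, capacities and demands are arbitrary real numbers. We seek \emph{strongly polynomial} algorithms, whose number of arithmetic operations is bounded in terms of the graph alone.

Our main result is such an algorithm with expected running time $m^{15/8+o(1)}$. On every simple graph this is polynomially faster than Orlin's bound of $O(m\log n\,(m+n\log n))$ \cite{Orl93}.

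\subsection{History, Context, and Significance}

\paragraph{Flows with Small Integer Data.}
Starting with Daitch and Spielman \cite{DS08}, interior point methods produced a series of faster flow algorithms \cite{Mad13,LS14}. Liu and Sidford \cite{LS20} reached time $m^{4/3+o(1)}U^{1/3}$ for maximum flow with capacities at most $U$. They asked for extensions to minimum-cost flow and for a milder dependence on $U$. Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva \cite{CKL22} answered both questions with an algorithm that takes time $m^{1+o(1)}$ on polynomially bounded integers. Its running time still grows with the bit length of the data.

\paragraph{The Quadratic Bound.}
Edmonds and Karp \cite{EK72} asked whether the dependence on the numbers can be removed entirely, and Tardos \cite{Tar85} proved that it can. Improvements followed quickly and ended with Orlin's algorithm of 1988 \cite{Orl93}. These algorithms solve the problem approximately at the largest remaining scale, and use the solution to delete or contract an edge permanently. One scale may settle only one edge, so the pattern takes quadratic time even if each scale takes linear time.

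\paragraph{Beyond One Scale at a Time.}
There has been recent progress on problems with only one kind of real data. For shortest paths with negative real lengths, Fineman \cite{Fin24} broke the $O(mn)$ bound, and Hair, Li, Li and Zhang \cite{HLLZ26} reached almost-linear time. For maximum flow with real capacities, Dadush, Orlin, Sidford and V\'egh \cite{DOSV26} improved on $O(mn)$ \cite{Orl13} for structured networks. In minimum-cost flow both kinds of data are real, and every cost scale can interact with every flow scale. We show that most of these interactions can be skipped.

\subsection{Our Results}

Arithmetic operations and comparisons take unit time. Our algorithms always return a correct answer, and all running times are in expectation.

\begin{theorem}[Minimum-Cost Flow]\label{thm:main}
There is a randomized strongly polynomial algorithm that, given an $m$-edge directed graph with real costs, capacities and demands, computes a minimum-cost flow or reports infeasibility in time $m^{15/8+o(1)}$.
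\end{theorem}

The same bound holds without capacities whenever an optimum exists. In that case Orlin's algorithm takes time $O(n\log n\,(m+n\log n))$, and ours is faster for $m\le n^{8/7-\eps}$. This includes optimal transport on sparse graphs with real lengths and masses.

The algorithm uses two subroutines for problems in which one kind of data consists of small integers. They are stated for the uncapacitated instances of Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:one}
Consider an instance with $m$ edges.
\begin{enumerate}
\item[(a)] If the costs are integers bounded by $m^{O(1)}$, an optimal flow and an integral optimal potential can be computed in time $m^{1+o(1)}$.
\item[(b)] If the demands are integers bounded by $m^{O(1)}$ and at most $k$ costs are nonzero, an optimal potential can be computed in time $(m+k^2)m^{o(1)}$.
\end{enumerate}
\end{theorem}

\subsection{Comparison to Previous Work}

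\paragraph{Strongly Polynomial Flow Algorithms:}
We delete edges as in \cite{Tar85} and contract them as in \cite{Orl93}. Lemma~\ref{lem:compare} is a proximity statement of the kind used in those papers. Replacing uncapacitated edges by a reachability relation on terminals is the compaction idea of \cite{Orl13,DOSV26}. We avoid computing the exact relation by assuming that sampled vertices are connected and bounding how often this assumption fails. Sampling to shorten reachability searches appears in \cite{UY91,BC18}. Our recursion on flow scales resembles Tarjan's recursion for hierarchies of strong components \cite{Tar83}. Our random spanning tree adapts constructions of R\"acke, M\k{a}dry and Sherman \cite{Rac08,Mad10,She13}.

\paragraph{Dynamic Interior Point Methods:}
Theorem~\ref{thm:one} uses the dynamic data structures of \cite{CKL24,BCK24}. Those papers also introduced the idea of contracting or deleting an edge once a barrier method makes its variable large, which they used to maintain strongly connected components. Our rebuilding scheme is a randomized relative of the rebuilding game in \cite{CKL22}.

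\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:over} motivates the algorithm. Section~\ref{sec:tech} develops tools for approximate potentials, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Appendix~\ref{app:tree} constructs the random tree. Appendices~\ref{app:ds} and~\ref{app:one} prove Theorem~\ref{thm:one}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Instances.}
To remove the capacity $\kappa$ of an edge $(u,v)$, add a vertex $x$ of demand $\kappa$, replace the edge by $(u,x)$ with the same cost and $(v,x)$ with cost zero, and lower the demand of $v$ by $\kappa$. We therefore consider
\[
\min\{c^Tf : B^Tf=b,\ f\ge0\},
\]
where $B$ is the edge-vertex incidence matrix and $b(S)$ is the required net inflow to a vertex set $S$. An \emph{instance} is such a problem with a feasible flow and no negative cycle. Its edges may be labelled \emph{free} or \emph{priced}, and free edges have cost zero.

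A \emph{potential} $y$ gives the edge $e=(u,v)$ the \emph{slack} $s_e(y)=c_e+y_u-y_v$. It is \emph{optimal} if all slacks are nonnegative and the edges of slack zero support a feasible flow.

By the max-flow min-cut theorem, the least total demand left unmet by a flow on an edge set $A$ is the maximum of $b(S)$ over sets $S$ entered by no edge of $A$. The \emph{width} of $e\in A$ is
\[
w_A(e)=\min\{b(S): e\text{ enters }S\text{ and no edge of }A\text{ leaves }S\},
\]
or $\infty$ if there is no such set. Widths are monotone in $A$. If $A$ supports a feasible flow, then $w_A(e)$ is the supremum of $f_e$ over such flows.

\begin{definition}
A potential $y$ is \emph{$\de$-feasible} if all slacks are at least $-\de$. Let $T_\de(y)=\{e:s_e(y)\le\de\}$. We call $y$ \emph{$(\D,\de)$-optimal} if it is $\de$-feasible and $b(S)\le\D$ for every set $S$ entered by no edge of $T_\de(y)$.
\end{definition}

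Thus $(0,0)$-optimal means optimal. If $y$ is $(\D,\de)$-optimal, the cut condition still holds when the edges outside $T_\de(y)$ get capacity $\D$. A feasible flow that respects these capacities is a \emph{witness} for $y$. Theorem~\ref{thm:one}(a) computes maximum flows, so it can test $(\D,\de)$-optimality and find a witness.

\paragraph{General notation.}
We enlarge $m$ by a constant factor so that it bounds the numbers of vertices and edges of all instances that we build, and we assume that $m$ is large. Set
\[
q=\lceil m^{1/4}\rceil,\qquad M=m^5 .
\]
The notation $\Ot$ hides polylogarithmic factors and $\Oh$ hides $m^{o(1)}$ factors. Isolated vertices are not stored. We pad instances to at least $q$ edges before applying Theorem~\ref{thm:one}, so that integers of size $m^{O(1)}$ are polynomially bounded for them.

We round only ratios of size $m^{O(1)}$, which takes $O(\log m)$ comparisons. Otherwise, numbers derived from the input are only added, compared, and multiplied by rationals with $\Ot(1)$ bits. On rational inputs their bit lengths therefore stay polynomial.

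\section{Algorithm Derivation and Motivation}\label{sec:over}

\subsection{Many cost scales in one round}
One call to Theorem~\ref{thm:one}(a) improves the cost tolerance $\de$ by a polynomial factor, which may delete just one edge. We want to delete about $q$ edges for much less than the price of $q$ calls.

Shift the costs by a potential so that they vanish on a spanning tree, keep the $q$ largest, and set the rest to zero. For an arbitrary tree, one tree edge might be responsible for all $q$ large costs. For a random tree of low expected congestion this is unlikely, and solving the truncated instance deletes $q/m^{o(1)}$ edges with constant probability. It remains to solve $\Oh(m/q)$ instances with $q$ priced edges each.

\subsection{Windows of flow scales}
We lower the flow tolerance $\D$ through a sequence of windows $[\Dl,\Du]$. Within a window we can remove the edges of width below $\Dl$. We can also contract the edges whose width will still exceed $\Du$ at the end of the round. An edge is therefore present in a window only if its width passes through that window during the round.

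Widths never increase from one round to the next. We choose windows that each involve about $q$ significant demands, and show that an edge passes through $\Oh(m/q)$ such windows in the whole algorithm. The total size of all subproblems is then $\Oh(m^2/q)$. This is not yet a gain, because a subproblem can have $q$ cost scales.

\subsection{Small and large subproblems}
Free edges constrain only the order of the potentials. The order relations that they force among the endpoints of priced edges change $O(q^2)$ times as $\D$ decreases. In a window with no change, the old potentials at those endpoints remain valid, and we can replace them by their ranks. One call to Theorem~\ref{thm:one}(a) then crosses the window. This takes care of small subproblems, since few of them need further work.

In a large subproblem we sample about $\sqrt q$ vertices and guess that those in the same component of free edges have equal potentials. Under this guess, short searches reduce the subproblem to $O(q)$ vertices. A wrong guess tends to split a $1/\sqrt q$ fraction of the graph from its component, so $\Ot(\sqrt q)$ guesses suffice. The total time is $\Oh(m^2/\sqrt q+mq^{7/2})$, which explains our choice of $q$.

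\section{Technical Ingredients}\label{sec:tech}

\subsection{Comparing potentials}

\begin{lemma}\label{lem:compare}
Let $y$ be $(\D,\de)$-optimal, let $y'$ be $\de$-feasible, and let $T=T_\de(y')$. Every $e\in T$ with $w_T(e)>\D$ has $s_e(y)\le3m\de$.
\end{lemma}
\begin{proof}
Let $z=y'-y$, and suppose that $e=(u,v)\in T$ has $s_e(y)>3m\de$. Then $z_v-z_u>2m\de$, so two consecutive values of $z$ between $z_u$ and $z_v$ differ by more than $2\de$. Let $S$ be the set of vertices above this gap. Every edge entering $S$ has slack above $\de$ under $y$, so $b(S)\le\D$. Every edge leaving $S$ has slack above $\de$ under $y'$. Hence $w_T(e)\le\D$.
\end{proof}

The \emph{blocks} of $(A,f,\tau)$ are the strongly connected components of the graph formed by $A$ and the reversals of the edges with $f_e>\tau$.

\begin{obs}\label{obs:block}
Let $f$ be feasible with $f_e\le\D\le\tau$ outside $A$. An edge of $A$ inside a block has $w_A(e)>\tau-m\D$. An edge of $A$ between blocks has $w_A(e)\le m\tau$.
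\end{obs}
\begin{proof}
In the first case, any set in the definition of $w_A(e)$ is left by a reversed edge. It is therefore entered by more than $\tau$ units of flow and left by at most $m\D$. In the second case, take the set reachable from the head of $e$.
\end{proof}

\subsection{Restriction and contraction}

The operation $\textsc{Restrict}(I,\tau)$ finds a feasible flow $f$ on the edge set $E$ of $I$ and removes the edges between the blocks of $(E,f,\tau)$. The new demands are those routed by $f$ on the remaining edges. The demand of any set changes by at most $m\tau$. By Observation~\ref{obs:block}, removed edges have width at most $m\tau$ in $I$, and remaining edges have width above $\tau$ in $I$.

\begin{lemma}\label{lem:restrict}
Let $I'=\textsc{Restrict}(I,\tau)$. For $\D\ge\tau$, a $(\D,\de)$-optimal potential of $I$ is $(M\D,\de)$-optimal for $I'$. A $(\D,\de)$-optimal potential of $I'$ becomes $(\D+m\tau,\de)$-optimal for $I$ after adding a suitable constant on each block.
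\end{lemma}
\begin{proof}
For the first claim, a witness carries at most $\D$ on each edge of slack above $\de$ and at most $m\tau$ on each removed edge. A set entered only by such edges has demand at most $m^2\D+m\tau$ in $I'$. For the second, shift the blocks in topological order so that the removed edges have nonnegative slack.
\end{proof}

The operation $\textsc{Contract}(I,y,\D,\de)$ takes a $(\D,\de)$-optimal $y$ and finds a witness $f$. Let $T=T_\de(y)$ and $\tau=2m^2\D$, and let $C$ be the set of edges of $T$ inside the blocks of $(T,f,\tau)$. The operation contracts the free edges of $C$ and discards free loops. It gives each priced edge $e\in C$ a priced reverse edge of cost $-c_e$. Finally it raises all priced costs by $3m^2\de$.

By Observation~\ref{obs:block},
\begin{equation}\label{eq:C}
\{e\in T:w_T(e)>2m^3\D\}\subseteq C\subseteq\{e\in T:w_T(e)>m^2\D\}.
\end{equation}
Edges outside $C$ have $f_e\le\tau$, so every union of blocks has $|b(S)|\le2m^3\D$.

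Among parallel priced edges we store only the cheapest, which represents the others and determines the same notion of $(\D,\de)$-optimality. Starting from $q$ priced edges, we thus never store more than $2q$. A potential is transferred to the new instance by using one representative of each contracted vertex, and back by copying values.

\begin{lemma}\label{lem:contract}
$I'=\textsc{Contract}(I,y,\D,\de)$ is an instance. For $\D'\le m\D$ and $\de'\ge\de$, a $(\D',\de')$-optimal potential $y'$ of either instance transfers to a $(\D',M\de')$-optimal potential of the other. The transfer changes each value by at most $M\de'$.
\end{lemma}
\begin{proof}
The flow $f$ projects to a feasible flow. Transferring $y$ changes its values by at most $m\de$, so the result $\bar y$ is $3m\de$-feasible before the costs are raised. Every negative cycle then costs at least $-3m^2\de$ and contains a priced edge. So $I'$ has no negative cycle.

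Suppose $y'$ belongs to $I$. By \eqref{eq:C} and Lemma~\ref{lem:compare}, its slacks on $C$ lie in $[-\de',3m\de']$. The transfer changes values by at most $3m^2\de'$ and slacks by at most $9m^2\de'$, which proves the claim.

Suppose $y'$ belongs to $I'$, and let $\de''=7m^2\de'$. In $I$, the potential $y'$ is $\de''$-feasible and has slack at most $\de''$ on $C$. We claim that $s_e(y')>3m\de''$ implies $f_e\le2m\D$. This is clear for $e\notin T$. For $e\in T$, apply Lemma~\ref{lem:compare} in $I'$ to $y'$ and $\bar y$, noting that $T\subseteq T_{\de''}(\bar y)$. It gives a set of demand at most $\D'$ that is entered by $e$ and left by no edge of $T$. Hence $f_e\le\D'+m\D$.

Now let $S$ be entered only by edges of slack above $3m\de''$. If $S$ is a union of blocks, then $b(S)\le\D'$ by optimality in $I'$. Otherwise $S$ splits a block. No edge of $C$ enters $S$, so an edge with $f_e>\tau$ leaves it. Then $b(S)<m\cdot2m\D-\tau=0$.
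\end{proof}

\subsection{Iterative refinement}

\begin{lemma}\label{lem:refine}
Let $y$ be $(\D,\de)$-optimal for an instance with $m'$ edges. In time $\Oh(m'+q^2)$ we can compute
(a) a $(\D,\de/M^2)$-optimal potential, and
(b) a $(\D/2,\de/2)$-optimal potential, provided there are $O(q)$ priced edges.
\end{lemma}
\begin{proof}
(a) Assume $\de>0$ and let $\de'=\de/M^2$. A maximum flow on $T_\de(y)$ routes a demand $b'$ with $b(S)\le b'(S)+\D$ for all $S$. Let $\hat c_e$ be $\min(s_e(y),7m\de)$ rounded up to a multiple of $\de'$. These costs have no negative cycle, since every slack is at least $-\de$. Solve the instance $(b',\hat c)$ by Theorem~\ref{thm:one}(a), obtaining $\hat f$ and $\hat y$.

The zero potential is $(0,2\de)$-optimal for that instance. By Lemma~\ref{lem:compare}, $\hat c_e\le6m\de$ on the support of $\hat f$, so the cap is not active there. Thus $y+\hat y$ has slack at least $-\de'$ everywhere and at most $0$ on that support. It is $(0,\de')$-optimal for $b'$, and hence $(\D,\de')$-optimal for $b$.

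(b) Assume $\D>0$ and let $I'=\textsc{Contract}(I,y,\D,\de)$, with $f$ and $C$ as above. Let $g$ be zero on $C$, and elsewhere let it be $f$ rounded down to a multiple of $\D/(2m)$. Since $g\le2m^2\D$, Theorem~\ref{thm:one}(b) gives a potential of $I'$ that is optimal for the demand $B^Tg$.

Under this potential, priced edges of $C$ and their reversals have slack at most $6m^2\de$. A set $S$ entered by no edge of slack at most $6m^2\de$ is therefore not crossed by $C$, and $b(S)\le(B^Tg)(S)+\D/2\le\D/2$. Transfer the potential to $I$ and apply (a).
\end{proof}

\begin{lemma}[Pruning]\label{lem:prune}
Let $\theta>0$. Given a $(0,\theta)$-optimal potential of an instance with $m'$ edges, we can compute in time $\Oh(m'+q^2)$ an edge set $E'$ that supports every optimal flow, such that $s_e(y^*)<\theta/M$ for every $e\in E'$ and every optimal potential $y^*$.
\end{lemma}
\begin{proof}
Compute a $(0,\de)$-optimal $y$ with $\de=\theta/M^2$. By Lemma~\ref{lem:compare}, $A=T_{3m\de}(y)$ supports every optimal flow. Let $E'$ consist of the edges of positive width in $A$, found by Observation~\ref{obs:block} with $\tau=0$. Applying Lemma~\ref{lem:compare} with the roles of $y$ and $y^*$ exchanged gives $s_e(y^*)\le9m^2\de$ on $E'$.
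\end{proof}

\subsection{Random spanning trees}
The last ingredient is proved in Appendix~\ref{app:tree}.

\begin{lemma}\label{lem:tree}
In time $\Oh(m)$ we can sample a spanning forest of an undirected graph such that each edge lies on at most $\alpha=m^{o(1)}$ fundamental cycles in expectation.
\end{lemma}

\section{Efficiently Skipping Scales}\label{sec:main}

\subsection{Reusing a potential}

\begin{lemma}\label{lem:guess}
Let $I$ have $m'$ edges, and let $Z$ be the set of endpoints of its priced edges. There is a procedure $\textsc{Guess}(I,y,\theta)$ that takes time $\Oh(m'+q)$ and has the following property. If some $(\D,\theta)$-optimal $y'$ satisfies $|y'_u-y_u|\le\theta$ on $Z$, then it returns an $(M\D,M\theta)$-optimal potential.
\end{lemma}
\begin{proof}
If $Z$ is empty, return zero. Otherwise sort the values $y_u$ for $u\in Z$, and split them into groups at the gaps larger than $4m\theta$. Let $t_1<\dots<t_R$ be one value from each group, and let $r_u$ be the index of the group of $u$. Maximize $b^Tp$ subject to
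\[
1\le p\le R,\qquad p_u=r_u\ \ (u\in Z),\qquad p_v\le p_u\ \text{ for every free edge }(u,v).
\]
A graph search from $Z$ in increasing order of $r_u$ tests feasibility, and we give up if the test fails. With an extra root vertex, this is the dual of an instance with small integer costs. Theorem~\ref{thm:one}(a) gives an integral optimum $p$. Return $y''_v=t_{p_v}$.

Suppose that $y'$ exists, and let $f$ be its witness. In each large gap choose a threshold at distance more than $\theta$ from both ends and from all values of $y'$. Let $p'_v$ be one plus the number of thresholds below $y'_v$. Then $p'$ is feasible, and $p'_u=p'_v$ on every free edge in $T_\theta(y')$. Since $p=p'$ on $Z$ and $b^Tp\ge b^Tp'$,
\[
\sum_{(u,v)\text{ free}}f_{uv}(p_u-p_v)\le\sum_{(u,v)\text{ free}}f_{uv}(p'_u-p'_v)\le m^2\D .
\]
So free edges have nonnegative slack under $y''$, and those of positive slack carry at most $m^2\D$ in total. On $Z$ we have $|y''-y'|\le5m^2\theta$. So priced edges have slack at least $-M\theta$, and those of slack above $M\theta$ carry at most $\D$ each. The cut condition follows.
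\end{proof}

\subsection{Instances with few terminals}

\begin{lemma}\label{lem:few}
Suppose an instance has $m'$ edges, of which $O(q)$ are priced, and has $O(q)$ nonzero demands. An optimal potential can be computed in time $\Oh(m'\sqrt q+q^3)$.
\end{lemma}
\begin{proof}
Give every priced edge a capacity larger than $\|b\|_1$ and remove it as in Section~\ref{sec:prelim}, labelling both new edges priced. Some optimal flow saturates none of these capacities, so optimal potentials restrict to optimal potentials of the given instance. Priced edges now enter sinks that have no free edges.

Let $Z$ be the set of \emph{terminals}, meaning vertices with a nonzero demand or a priced edge. Give each vertex the weight $\omega(v)=\deg(v)/m'+1_Z(v)/|Z|$. The total weight is $O(1)$. We maintain an edge set $E$ that supports every optimal flow. The connected components of its free edges are called \emph{classes}. Repeat the following steps.
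\begin{enumerate}
\item Make each vertex a \emph{landmark} with probability $1-e^{-\sqrt q\,\omega(v)}$, independently and afresh.
\item If a terminal reaches no landmark along free edges of $E$, and this is the first such iteration for it, search from it and store a free \emph{shortcut} to each terminal that it reaches. Do the same in the backward direction.
\item Form a relaxed instance from $E$, all stored shortcuts, and one hub per class. A hub is joined to the landmarks of its class by free edges in both directions. Compute an optimal potential $\tilde y$ of the relaxed instance.
\item By binary search over the slacks, find the least $\theta\ge0$ such that $T_\theta(\tilde y)\cap E$ supports a feasible flow. If $\theta=0$, that flow is optimal and we stop. Otherwise shrink $E$ by Lemma~\ref{lem:prune}.
\end{enumerate}
Given an optimal flow, Theorem~\ref{thm:one}(b) with zero demands on its residual graph gives an optimal potential.

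\emph{Time per iteration.}
With high probability, every set searched in step 2 has weight $\Ot(q^{-1/2})$, because it has no landmark. Over all iterations, these searches take time $\Ot(m'\sqrt q)$ and store $\Ot(q^{3/2})$ shortcuts.

The relaxed instance has no negative cycle, because no priced edge lies on a cycle. To solve it, keep only the terminals, their hubs, the priced edges and the shortcuts. Add a free edge from a terminal to its hub if it reaches a landmark, and from the hub to the terminal if a landmark reaches it. Two graph searches find these edges. This preserves free reachability among terminals, since a pair that is not connected through its hub has a stored shortcut if it is connected in $E$.

Orlin's algorithm \cite{Orl93} solves the small instance in time $\Ot(q\cdot q^{3/2})$. Assign to each vertex the least potential of a terminal that reaches it along free edges, or the largest terminal potential if there is none. This is feasible and leaves the terminals unchanged, so it is optimal. Apart from the searches in step 2, an iteration takes time $\Oh(m'+q^{5/2})$.

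\emph{Number of iterations.}
Fix an optimal pair $(f^*,y^*)$. For $\sigma>0$, split the classes by removing the free edges with $s_e(y^*)\ge\sigma$. Let $X_\sigma$ be the set of vertices outside the heaviest piece of their class. Let $\sigma_1$ be the largest $\sigma$ with $\omega(X_\sigma)\ge q^{-1/2}$, or $0$ if there is none.

If we remove only the edges of slack strictly above $\sigma_1$, the vertices outside the heaviest pieces weigh less than $q^{-1/2}$. With probability at least $1/e$, none of them is a landmark. In that case $y^*$ varies by at most $m\sigma_1$ over the landmarks of a class, so it extends to an $m\sigma_1$-feasible potential of the relaxed instance. Lemma~\ref{lem:compare} bounds the slacks of $\tilde y$ on the support of $f^*$, giving $\theta\le3m^2\sigma_1$.

Then either we stop, or pruning removes all edges with $s_e(y^*)\ge\sigma_1$. In the latter case the class weight of each vertex in $X_{\sigma_1}$ is at least halved. This happens $O(\log m)$ times per vertex, so the expected number of iterations is $\Ot(\sqrt q)$.
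\end{proof}

\subsection{Recursion on flow scales}

Fix an instance $I_0$ with demands $b$ and at most $q$ priced edges, and a tolerance $\de_0\ge0$. We compute a $(0,\de_0)$-optimal potential. Set
\[
D=\lceil\log_{4/3}m\rceil+2,\qquad L=M^{2D+4},\qquad \de_d=L^{2d}\de_0 .
\]
Algorithm~\ref{alg:solve} works on an instance $I$, with demands $b_I$, obtained from $I_0$ by restrictions and contractions. Let $|I|$ be its number of free edges.

The \emph{clusters} of a call are the connected components of the union of the sets $C$ used in these contractions, regarded as sets of vertices of $I_0$. A cluster $S$ has \emph{density} $|b(S)|/(2m|S|)$. It is \emph{heavy} if its density exceeds $\Dl$, and \emph{light} otherwise. A union of light clusters has density at most $\Dl$.

\begin{algorithm}[h]
\caption{$\textsc{Solve}(I,y,\Dl,\Du,d)$. Takes a $(\Du,\de_d)$-optimal potential $y$ of $I$. Returns a $(\Dl,\de_d)$-optimal potential.}\label{alg:solve}
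\DontPrintSemicolon
If $y$ or $\textsc{Guess}(I,y,L\de_d/M)$ is $(L^2\Dl,L\de_d)$-optimal, refine it and return.\;
If there are at most $4q$ heavy clusters and $|I|\ge q^{5/2}$, use Lemma~\ref{lem:few}, refine and return.\;
$\D\gets$ the point of $[L\Dl,\Du/L]$ nearest to the median density of the heavy clusters.\;
$y\gets\textsc{Solve}(\textsc{Restrict}(I,L\D),y,L\D,\Du,d+1)$. Refine $y$ to be $(\D/L,\de_d)$-optimal for $I$.\;
$y\gets\textsc{Solve}(\textsc{Contract}(I,y,\D/L,L\de_d),y,\Dl,\D/L,d+1)$. Refine $y$ and return.\;
\end{algorithm}

Potentials pass to and from recursive calls by Lemmas~\ref{lem:restrict} and~\ref{lem:contract}. To \emph{refine} is to apply Lemma~\ref{lem:refine}(b) until the required tolerances hold, and we also do this before entering a call. All losses are $L^{O(1)}$, so $O(\log^2m)$ applications suffice. The first call has $\Dl=0$, $\Du=\|b\|_1$, $d=0$, and a feasible potential from Theorem~\ref{thm:one}(b) with zero demands.

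Along a path of calls, restriction thresholds grow by factors of at least $L^2$, and the last one equals $\Dl$. Hence
\begin{equation}\label{eq:dem}
|b_I(S)-b(S)|\le2m\Dl\quad\text{for every set $S$ of vertices of $I$.}
\end{equation}
Contraction parameters decrease along the path, and the last one equals $\Du$. The contractions raise a priced cost by at most $\de_d$ in total. A call is \emph{hard} if it does not return in line 1.

\begin{lemma}\label{lem:depth}
Algorithm~\ref{alg:solve} is correct and has recursion depth at most $D$. Line 2 takes time $\Oh(|I|\sqrt q)$. The other nonrecursive work of a call takes time $\Oh(|I|+q^2)$.
\end{lemma}
\begin{proof}
We first implement line 2. Let $Z$ contain the endpoints of priced edges and the vertices of $I$ in heavy clusters. A cluster with several vertices of $I$ consists of endpoints of priced edges, so $|Z|=O(q)$. Every other vertex is a light cluster. By \eqref{eq:dem}, these vertices have total absolute demand at most $\eps=4m^2\Dl$.

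Move their demands to one vertex $t\in Z$. Join $t$ to and from the rest of $Z$ by priced edges whose cost exceeds the sum of all absolute costs. All but $\eps$ of the new demand can be met without the new edges, so an optimal flow puts at most $2\eps$ on them. Lemma~\ref{lem:few} therefore gives a $(3\eps,0)$-optimal potential of $I$, which we refine.

It remains to bound the depth. Consider a hard call with $k$ heavy clusters. It has $\Du>L^2\Dl$, so line 3 is well defined. Also $k\ge1$. Indeed, the pairs of opposite edges that connect a cluster have slack at most $3\de_d$. A set entered by no edge of $T_{L\de_d}(y)$ is thus a union of clusters, and if $k=0$ its demand is at most $4m^2\Dl$.

We show that a hard child has at most $3k/4$ heavy clusters. Let $\mu$ be the median density. If $\mu>\Du/L$, the window of the first child is a point and that child is not hard. Otherwise $L\D\ge\mu$, and it has at most $k/2$ heavy clusters.

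If $\mu<L\Dl$, the second child is likewise not hard. Otherwise $L\Dl\le\D\le\mu$. Every new cluster has $|b(S)|\le3m^3\D/L$, and the old light clusters have total absolute demand at most $2m^2\D/L$. So each old cluster of density at least $\mu$ merges with another heavy cluster. There are at least $k/2$ such clusters, and every new heavy cluster contains an old one. At most $3k/4$ remain.
\end{proof}

For the analysis only, let $y^*$ be a $\de_0$-feasible potential of $I_0$, and let $E^*\subseteq T_{\de_0}(y^*)$ support a feasible flow $f^*$. Write $w(e)$ for widths in the full edge set of $I_0$. Write $w^*(e)$ for widths in $E^*$, with $w^*(e)=0$ outside $E^*$.

\begin{lemma}\label{lem:path}
The following hold for a hard call at depth $d$.
\begin{enumerate}
\item[(a)] For $\D\le\Du$, a $(\D,\de_d)$-optimal potential of $I$ lifts to a $(\D+2m\Dl,M^d\de_d)$-optimal potential of $I_0$. The lift adds a constant on each connected component of $I$.
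\item[(b)] Edges removed by restrictions above the call have $w(e)\le2m\Dl$. Free edges of $I$ have $w(e)\ge\Dl/2$.
\item[(c)] If there is a contraction above the call, free edges of $I$ have $w^*(e)\le M\Du$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Lemmas~\ref{lem:restrict} and~\ref{lem:contract} along the path. The flow tolerance stays below $2\Du$, so Lemma~\ref{lem:contract} applies.

(b) Suppose $e$ is removed at threshold $\tau$, and let $\tau'\le\tau/L^2$ be the previous threshold, or $0$. Some set entered by $e$ has current demand at most $m\tau$ and is left only by edges removed earlier. By induction and \eqref{eq:dem}, every feasible flow of $I_0$ has $f_e\le m\tau+2m\tau'+2m^2\tau'\le2m\tau$.

Next suppose that $e$ enters a set $S$ that is left by no edge of $I_0$ and has $b(S)<\Dl/2$. At a contraction on the path, with parameter $\D\ge\Dl$, the demand of $S$ is at most $3m\D$. By \eqref{eq:C}, no edge of $C$ enters $S$, so $S$ survives as a set left by no edge. At the last restriction its demand is below $\Dl$, so $e$ is removed.

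(c) Let the last contraction take place in an instance $J$ at depth $i$, with a $(\Du,\de_i)$-optimal $y$. By (a), $y$ lifts to a $(3m\Du,M^i\de_i)$-optimal potential of $I_0$. Suppose a feasible flow $f$ on $E^*$ has $f_e>M\Du$.

By Lemma~\ref{lem:compare}, every edge with flow above $3m\Du$ has slack at most $3mM^i\de_i$ in $I_0$. By (b), such an edge has not been removed in $J$. So it is already contracted or lies in $T=T_{L\de_i}(y)$. If $e$ is present in $J$, it follows that $e\in T$ and $w_T(e)\ge(M-3m^2-2m)\Du$. By \eqref{eq:C}, $e$ is contracted.
\end{proof}

\begin{lemma}\label{lem:critical}
There is a set of $O(q^2)$ numbers that meets the interval $[\Dl,2\Du]$ of every hard call.
\end{lemma}
\begin{proof}
Let $Z$ be the set of endpoints of priced edges of $I_0$. Let $H_\tau$ consist of the free edges of $I_0$ and the reversals of those with $f^*_e>\tau$. Consider the reachability relation of $H_\tau$ on $Z$, together with the set of priced edges with $f^*_e>\tau$. Both are monotone in $\tau$, so they change at $O(q^2)$ values.

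Suppose that a hard call has no such value in $[\Dl,2\Du]$. Lift its potential $y$ to $I_0$, and let $\theta=3mM^d\de_d$. By Lemma~\ref{lem:compare}, edges with $f^*_e>2\Du$ have slack at most $\theta$. Since nothing changes in the interval, two facts follow. Priced edges with $f^*_e>\Dl$ have slack at most $\theta$. Also, $y_v\le y_u+m\theta$ whenever $u\in Z$ reaches $v\in Z$ in $H_{\Dl}$. Define
\[
y'_v=\min\{y_u: u\in Z\text{ reaches }v\text{ in }H_{\Dl}\},
\]
with $y'_v=\max_{u\in Z}y_u$ if there is no such $u$. Then $|y'-y|\le m\theta$ on $Z$. Under $y'$, all free edges have nonnegative slack, and those with $f^*_e>\Dl$ have slack zero. Thus $f^*$ shows that $y'$ is $(m\Dl,2m\theta)$-optimal for $I_0$.

Transfer $y'$ down to $I$ by Lemmas~\ref{lem:restrict} and~\ref{lem:contract}. They apply because $M^{d+1}\Dl\le\Du$. The result is $(M^{d+1}\Dl,M^{2d+1}\de_d)$-optimal. After undoing the constants added by the lift, it is within $L\de_d/M$ of $y$ at the endpoints of priced edges. By Lemma~\ref{lem:guess} the call returns in line 1, a contradiction.
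\end{proof}

\begin{lemma}\label{lem:time}
Let $N_e$ be the number of edges $a$ with $w^*(e)<f^*_a\le w(e)$. Algorithm~\ref{alg:solve} solves $I_0$ in time
\[
\Oh\Big(q^{9/2}+m\sqrt q+q^{-1/2}\sum_eN_e\Big).
\]
\end{lemma}
\begin{proof}
Call $[\Dl/2,M\Du]$ the \emph{extended window} of a call. Windows of siblings are separated by a factor $L^2$, so the extended windows at one depth are disjoint. By Lemma~\ref{lem:critical} there are $\Ot(q^2)$ hard calls. Charge every other call, except the root, to its parent. The hard calls with $|I|<q^{5/2}$ cost $\Oh(q^{9/2})$ in total.

A hard call is \emph{crowded} if it has more than $4q$ heavy clusters. A hard call with $|I|\ge q^{5/2}$ costs $\Oh(|I|\sqrt q)$. Unless it is the root, its parent is at least as large and passed line 2, so the parent is crowded. It suffices to bound the total size of the crowded calls.

Only one call per depth has no contraction above it. Consider any other crowded call. Each heavy cluster is crossed by an edge with $f^*_a>\Dl$, which gives at least $2q$ distinct edges. At least $q$ of them are free, and each of those is either removed or present in $I$. By Lemma~\ref{lem:path}, they have $f^*_a\le M\Du$. So the extended window contains at least $q$ of the values $f^*_a$.

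By the same lemma, the extended window meets $[w^*(e),w(e)]$ for every free edge $e$ of $I$. Among disjoint intervals that meet this interval, all but two lie in its interior. Hence $e$ belongs to at most $3+N_e/q$ crowded calls per depth. Summing over edges and depths proves the bound.
\end{proof}

\subsection{Algorithm}

\begin{algorithm}[h]
\caption{$\textsc{MinCostFlow}(E,b,c)$. Takes an instance. Returns an optimal flow.}\label{alg:main}
\DontPrintSemicolon
Sample a spanning forest of $E$ by Lemma~\ref{lem:tree}. Let $c'$ be the costs $c$ shifted by a potential so that they vanish on the forest.\;
$\de\gets$ the $(q+1)$-st largest value $|c'_e|$, or $0$ if $|E|\le q$.\;
Form $I_0$: the $q$ edges with largest $|c'_e|$ are priced at $c'_e+m\de$, and the others are free.\;
Compute a $(0,\de_0)$-optimal potential $y$ of $I_0$ by Algorithm~\ref{alg:solve}, with $\de_0=2m\de$.\;
If $\de=0$, return a feasible flow on $T_0(y)$.\;
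Shrink $E$ by Lemma~\ref{lem:prune}, applied to the costs $c'$ with $\theta=3m\de$. Go to line 1.\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove the capacities, which leaves an acyclic graph, and test feasibility by a maximum flow. Then run Algorithm~\ref{alg:main}.

Zeroing the free costs lowers the cost of a cycle by at most $m\de$, so $I_0$ has no negative cycle. Its costs differ from $c'$ by at most $m\de$, so $y$ is $(0,3m\de)$-optimal for $c'$. By Lemma~\ref{lem:prune}, $E$ always supports every optimal flow. When $\de=0$ the potential $y$ is optimal, so the output is correct.

Fix an optimal flow $f^*$ and the slack vector $s^*$ of an optimal potential. Consider a round, and let $F$ contain the $\lfloor q/(2\alpha)\rfloor$ edges of $E$ with largest $s^*_e$. With probability at least $1/2$, at most $q$ fundamental cycles meet $F$. If this happens and $\de>0$, some fundamental cycle avoids $F$ and has absolute cost at least $\de$. Its cost is a signed sum of entries of $s^*$, so one of its edges has $s^*_e\ge\de/m$. The same then holds for all edges of $F$, and line 6 deletes them. The expected number of rounds is therefore $\Oh(m/q)$.

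In each round apply Lemma~\ref{lem:time} with $E^*=\{e\in E:s^*_e\le\de\}$ and with the potential whose slacks for $c'$ are $s^*$. The edge set of the next round lies in $E^*$. For a fixed $e$, the intervals $(w^*(e),w(e)]$ of different rounds are thus disjoint, and the numbers $N_e$ sum to at most $m$ over all rounds. The total time is
\[
\Oh\Big(\frac mq\big(q^{9/2}+m\sqrt q\big)+\frac{m^2}{\sqrt q}\Big)=m^{15/8+o(1)}.\qedhere
\]
\end{proof}

\section{Conclusion}

\paragraph{Limits of the Method:}
We do not reach almost-linear time, and our bound is below $mn$ only for sufficiently sparse graphs. The exponent balances the $\sqrt q$ passes in Lemma~\ref{lem:few} against $q^2$ hard calls of size $q^{5/2}$. We know no reason for either quantity to be optimal. However, since $q\le m$, any version that pays $\sqrt q$ passes for $q$ deletions stops at $m^{3/2}$.

\paragraph{Open Questions:}
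Can the potential passed to \textsc{Guess} be chosen so that only $\Ot(q)$ calls are hard? Can the algorithm be made deterministic? The main question is whether minimum-cost flow has a strongly polynomial algorithm that runs in almost-linear time.

\appendix

\section{Proof of Lemma~\ref{lem:tree}}\label{app:tree}

Work in a connected graph with $m'$ edges and positive weights $u$. For an edge $a$ of a spanning tree $T$, let $\load_T(a)$ be the weight of the cut defined by $T-a$. For $a\notin T$, let $\load_T(a)=0$. We sample a tree with $\E\,\load_T(a)\le m^{o(1)}u_a$ for all $a$. Unit weights then give the lemma.

Let $K=2^{\sqrt{\log m}}$. If $m'\le K$, take a maximum-weight spanning tree. Otherwise let $j=\lceil m'/K\rceil$. We first construct a random forest $F$ with $O(j)$ components, taking $F$ empty if there are at most $j$ vertices.

Start with penalties $p_a=1$ and repeat the following. Compute a low-stretch tree \cite{AN12} for the lengths $p_a/u_a$ and weights $u$. In time $\Ot(m')$ this gives a tree with $\sum_ap_a\rho_a\le\sigma\sum_ap_a$, where $\rho_a=\load_T(a)/u_a$ and $\sigma=\Ot(1)$. Let $R\ge1$ be the $j$-th largest $\rho_a$. Give the tree mass $1/R$, and multiply each $p_a$ by $1+\min(\rho_a,R)/R$. Stop when the total mass reaches $1$.

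The sum of the penalties stays below $m'e^{2\sigma}$. For each $a$, the values $\min(\rho_a,R)/R$ therefore sum to $\Ot(1)$ over the iterations. In each iteration this value is $1$ for $j$ edges, so there are $\Ot(K)$ iterations. Choose a tree $T$ with probability proportional to its mass. Then $\E\min(\rho_a,R)=\Ot(1)$.

Mark the endpoints of the $j$ edges with largest $\rho_a$, and the branching vertices of the subtree that they span. Delete the least loaded edge from each path between consecutive marked vertices, obtaining $F$. Each component of $F$ has one marked vertex. For $a\in F$, let $S_a$ be the side of $a$ in its component without the mark. The boundary of $S_a$ in $T$ consists of $a$ and at most one edge of no greater load. So $u(\partial S_a)\le2\,\load_T(a)$, and $\E[1_{a\in F}\,u(\partial S_a)]=\Ot(u_a)$.

Contract $F$ and sparsify by \cite{BK96}. This gives $\Ot(j)$ edges with unbiased weights, and with high probability every cut keeps at least half its weight. Recursively sample a tree $T'$, with factor $\alpha'$, and return $F\cup T'$.

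Given $F$, an edge $e\notin F$ has expected load at most $2\alpha'u_e$. A tree path that uses $a\in F$ either has exactly one end in $S_a$ or uses an edge of $T'$ in $\partial S_a$. So the expected load of $a$ is at most $(1+2\alpha')u(\partial S_a)$. Each of the $O(\sqrt{\log m})$ levels thus loses a factor $\Ot(1)$, and the time is $\Ot(Km)$. Failures of sparsification, after which any spanning tree will do, add $o(1)$ to the expectation. \qed

\section{Additional Preliminaries}\label{app:ds}

Consider an $m$-edge graph with positive lengths $\ell$ and a gradient $g$, both of polynomially bounded range, under adaptive edge insertions and deletions. Write $\|v\|_\ell=\sum_e\ell_e|v_e|$. A \emph{flat forest} is a forest whose vertices and edges are copies of those of the graph, with at most $\gamma$ copies of each. We use the following published results. High degrees are handled by replacing vertices with paths of negligible length.

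\begin{theorem}[\cite{CKL24,BCK24}]\label{thm:ds}
For some constant $a>0$ and $\gamma=\exp(O(\log^{1-a}m))$, the following can be maintained explicitly with initialization time $\gamma m$ and amortized update time $\gamma$.
\begin{enumerate}
\item \emph{Min-ratio cycles} \cite{CKL24}. A closed walk, given by at most $\gamma$ edges and paths in maintained flat forests. Its ratio of gradient to length is within a factor $\gamma$ of the minimum of $g^Tv/\|v\|_\ell$ over circulations $v$.
\item \emph{Sparse neighborhood covers} \cite{CKL24}. For a given radius $\rho$, a flat forest with marked vertices. Vertices at distance at most $\rho$ have marked copies in a common tree, and marked vertices of one tree are within forest distance $\gamma\rho$.
\item \emph{Tree cut sparsifiers} \cite{BCK24}. Regarding $\ell$ as capacities, a capacitated tree containing the vertices, in which the minimum cut between any two vertex sets is between $1$ and $\gamma$ times that of the graph. A tree edge is maintained whose ratio of cut gradient to tree capacity is within a factor $\gamma$ of the minimum of $g^Tv/\|v\|_\ell$ over $v=By$.

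The tree comes with a directed acyclic \emph{layer graph}, which has a node for each graph edge and each tree edge and at most $\gamma$ paths into any node. The node of a tree edge reaches all graph edges crossing its cut. The edges that it reaches have total capacity at most $\gamma$ times its own.
\end{enumerate}
\end{theorem}

A \emph{sampled vector} $v$ of \emph{mass} $\mu$ supports two queries. One returns an entry $v_e$. The other draws a random vector $\xi$, equal to $0$ or to some $\pm1_e/\ell_e$, with $\E\xi=v/\mu$. In particular $\|v\|_\ell\le\mu$.

\begin{lemma}\label{lem:oracle}
Let $W$ be the cycle space $\ker B^T$ or the cut space $\operatorname{im}B$ of a connected graph. For a larger $\gamma$ of the same form, we can support updates to $\ell$ and $g$, and the first operation below, in amortized time $\gamma$. The second takes amortized time $\gamma k$.
\begin{itemize}
\item $\textsc{Descend}(\kappa)$ returns a sampled $v\in W$ with $g^Tv\le-\kappa\mu/\gamma$, or certifies that $|g^Tv|\le\kappa\|v\|_\ell$ for all $v\in W$.
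\item $\textsc{Regress}(r)$ takes an integer vector with $k$ nonzeros. It returns an integral sampled $v\in r+W$ of mass at most $\gamma\min_{v'\in r+W}\|v'\|_\ell$.
\end{itemize}
Returned vectors can be queried in time $\gamma$, also after later updates, with respect to the lengths at their creation.
\end{lemma}
\begin{proof}
With top trees \cite{AHLT05}, a forest path is a sampled vector whose mass is its length. For the cut of a tree edge, maintain at each node of the layer graph the sum of $\ell_e$ over all paths from that node to graph edges $e$. Draw such a path with probability proportional to $\ell_e$. If $e$ crosses the cut, accept it with probability one over the number of paths from the tree edge to $e$. The mass is at most $\gamma^2$ times the capacity of the tree edge. Parts 1 and 3 now give \textsc{Descend}.

To sample a linear combination of paths or cuts, choose a term in proportion to its mass. To evaluate an entry, use prefix sums of the terms sorted along Euler tours. Recording the history of each memory cell allows queries to old versions with logarithmic overhead.

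For \textsc{Regress} in the cycle space, use part 2 at all radii that are powers of two. In each tree, connect the marked copies of vertices in the support of $B^Tr$ by a star of forest paths. These $k\gamma^{O(1)}$ paths preserve distances among those vertices within a factor $\gamma^{O(1)}$. Route $B^Tr$ optimally on them by \cite{CKL22}.

In the cut space, temporarily delete the support $Q$ of $r$. Take the subtree spanned by the endpoints of $Q$. Keep the lightest edge on each path between consecutive endpoints or branching vertices, and contract all other tree edges. On the resulting tree of size $O(k)$, minimize
\[
\sum_{e\in Q}\ell_e|r_e+(By)_e|+\sum_{\text{tree edges }uv}\mathrm{cap}(uv)\,|y_u-y_v| .
\]
This is dual to an integer minimum-cost circulation, so \cite{CKL22} gives an integral optimum. Any potential on the graph extends to the tree with a loss of at most $\gamma$, by taking nested minimum tree cuts for its level sets. So the optimum is within $\gamma$ of $\min\|r+By\|_\ell$. Return $r+By$, which is explicit on $Q$ and a combination of $O(k)$ tree cuts elsewhere.
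\end{proof}

\section{Proof of Theorem~\ref{thm:one}}\label{app:one}

Both parts use one procedure. It finds zero coordinates of an unknown nonnegative vector $\bar c$ by adding to its iterate, in expectation, directions that are equivalent to vectors complementary to $\bar c$.

\begin{lemma}\label{lem:engine}
Let $W$ be as in Lemma~\ref{lem:oracle}, let $m^4\le U\le m^{O(1)}$, and let $\Lambda=U^8$. Let $c$ be a known integer vector with $\|c\|_\infty\le U$. Suppose that some $\bar c\in c+W^\perp$ has all entries in $\{0\}\cup[1/U,U]$.

There is a procedure that grows a set $A$ of edges, initially empty, in phases. The caller begins a phase by supplying an integer vector $p$, and may end it after any addition to $A$. Suppose that for each phase there are $z\in p+W$ and $x^*\ge0$ such that, while the phase lasts and $\bar c$ vanishes on $A$,
\begin{equation}\label{eq:promise}
\|z\|_1\le U\Lambda,\qquad \bar c^Tx^*=0,\qquad |z_e-x^*_e|\le1\ \ (e\notin A),\qquad \sum_{e\notin A}x^*_e\ge\Lambda/4 .
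\end{equation}
Suppose also that the vectors $p$ have at most $N=O(m^2)$ nonzeros in total. Then with probability at least $0.9$, the vector $\bar c$ vanishes on $A$ throughout and all phases end within time $\Oh(m+N)$.
\end{lemma}

\begin{proof}
Let $h=\lceil\log\log m\rceil$, $K=\lceil m^{1/h}\rceil$ and $R=\lceil11\log_2U\rceil$. Set
\[
\Gamma=6(1+\gamma)^{h+1},\qquad \kappa=\frac1{32\Gamma(4R)^h},
\]
and let $\eps$ be the largest power of two at most $\kappa/(3\gamma)$. Then $K$ and $1/\eps$ are $m^{o(1)}$.

\emph{State.}
For $e\notin A$ we keep a number $x_e$, initially $1/(2U)$. If it falls below $1/(4U)$, we reset it to $1/(2U)$. If it reaches $U^4/2$, we add $e$ to $A$. Outside $A$, let $\ell_e$ be the power of two in $[1/x_e,2/x_e)$, and let $g_e=c_e-1/x_e$. On $A$, let $\ell_e=U^{-7}$ and $g_e=c_e$. Rounding $g$ to $O(\log m)$ bits is absorbed by the slack in the inequalities below. Define
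\[
\Phi=\sum_{e\notin A}\Big(\bar c_ex_e+\log\frac{U^4}{x_e}\Big).
\]
Every term is nonnegative. Resets and additions to $A$ do not increase $\Phi$. We analyze the process up to the first addition of an edge with $\bar c_e>0$. Until then $\nabla\Phi=g+\bar c-c$, which agrees with $g$ on $W$.

A \emph{step} along a sampled vector $v$ of mass $\mu$ draws $\xi$ and adds $\eps\xi$ to $x$, ignoring coordinates in $A$. It changes one coordinate by a relative amount of at most $\eps$, so
\begin{equation}\label{eq:step}
\E[\text{change in }\Phi]\le\eps\,\nabla\Phi^Tv/\mu+\eps^2 .
\end{equation}

\emph{Maintaining a direction.}
Suppose $p$ has $k$ nonzeros, and let $h'\le h$ be least with $K^{h'}\ge k$. We store sampled vectors $v^0,\dots,v^{h'}$ with masses $\mu_l$. When $x_e$ changes, the entry at $e$ is \emph{erased} from all of them. This means that later draws of $e$ are discarded, and the masses stay unchanged.

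Let $t_l$ be the last time that a level at least $l$ was rebuilt. To \emph{rebuild} level $J$, set the vectors and masses below level $J$ to zero, and let $v^J=\textsc{Regress}(r)$. Here $r=p$ if $J=h'$. Otherwise $r$ is the sum of the entries erased from levels above $J$ since time $t_{J+1}$. By induction, $\sum_lv^l\in p+W$ right after every rebuild.

A phase begins by rebuilding level $h'$, and then repeatedly calls $\textsc{Descend}(\kappa)$. If the call returns a vector, we take a \emph{centering step} along it. Otherwise we draw $J\in\{0,\dots,h'\}$ with $\Pr[J\ge l]=K^{-l}$, rebuild level $J$, and take a \emph{progress step} along $v=\sum_lv^l$, with mass $\mu=\sum_l\mu_l$.

In expectation, a changed coordinate takes part in at most $K$ rebuilds of a level before a higher level is rebuilt. The top level is rebuilt with probability at most $1/k$ per step. Thus the expected amortized time per step is $m^{o(1)}$.

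\emph{Effect of a step.}
By \eqref{eq:step}, a centering step lowers $\Phi$ by at least $\eps^2$ in expectation. For a progress step, let $G=\sum_{e\notin A}x^*_e/x_e$ and $\beta=\lceil\log_2G\rceil$. By \eqref{eq:promise}, $G\ge U^4/4$ and $1\le\beta\le R$. Moreover,
\[
\|z\|_\ell\le2G+8Um+U^2\le3G,\qquad \nabla\Phi^Tz\le-G+5Um\le-G/2 .
\]
Since $v-z\in W$, the certificate from \textsc{Descend} gives $\nabla\Phi^Tv\le-G/2+\kappa(\mu+3G)$. Hence
\begin{equation}\label{eq:prog}
\E[\text{change in }\Phi\mid J]\le2\eps\kappa-\frac{\eps G}{4\mu}.
\end{equation}
When level $J$ is rebuilt, $z-\sum_{l>J}v^l$ lies in $r+W$, so $\mu_J\le\gamma(3G+\sum_{l>J}\mu_l)$. Let $\beta_l$ be the largest value of $\beta$ at the times $t_l,\dots,t_{h'}$, with $\beta_{h'+1}=0$. Unrolling the recurrence shows that if $\beta_1\le\beta$ before the rebuild, then $\mu\le\Gamma G$ after it.

\emph{Amortization.}
Let $a_l=\eps/(4\Gamma(4R)^l)$, so that $2\eps\kappa=a_h/4$, and define
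\[
\Psi=\Phi+\sum_{l=1}^{h'}a_lK^l\beta_l .
\]
Before the rebuild of a progress step, let $j\ge1$ be least with $\beta_j\le\beta$. If $j=1$, the last term of \eqref{eq:prog} contributes at most $-a_0$. If $j>1$, then with probability $K^{-(j-1)}$ we have $J\ge j-1$, and $\beta_{j-1}$ drops to $\beta$. This contributes at most $-a_{j-1}$.

No $\beta_l$ with $l<j$ increases. For $l\ge j$, the value $\beta_l$ changes with probability at most $K^{-l}$, and by at most $R$. The expected change in $\Psi$ is therefore at most
\[
\frac{a_h}4-a_{j-1}+R\sum_{l\ge j}a_l\le-\frac{a_h}4\le-\eps^2 .
\]
Initially $\Phi=\Ot(m)$, and starting a phase raises $\Psi$ by at most $2RKk$. Let $P=\Oh(m+N)\le U$ bound the sum of these quantities. By optional stopping, the expected number of steps is at most $P/\eps^2$, and Markov's inequality bounds the time.

Just before an edge with $\bar c_e>0$ is added to $A$, we would have $\Psi\ge U^3/2$. By the maximal inequality for nonnegative supermartingales, this has probability at most $2P/U^3$.
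\end{proof}

In both applications, $U$ is a sufficiently large power of $m$. We check the final answer, and restart if it is wrong or the time bound is exceeded.

\begin{proof}[Proof of Theorem~\ref{thm:one}(a)]
Join a new root to and from every vertex by edges of cost $\|c\|_1+1$. No optimal flow uses them. Replace $c_e$ by $20m^2c_e+\zeta_e$, with independent uniform $\zeta_e\in\{1,\dots,10m\}$. Optimal flows for the new costs are optimal for the old ones.

We argue as in the isolation lemma \cite{MVV87}. Given the other costs, at most one value of $\zeta_e$ admits optimal flows both with and without $e$ in their support. So with probability at least $0.9$ all optimal flows have the same support. The optimum $f^*$ is then unique, and its support is a forest.

By strict complementarity and total unimodularity, each edge outside this forest has slack at least $1$ under some integral optimal potential. The root edges bound all slacks by $m^{O(1)}$. Let $\bar c$ be the average of these slack vectors, and apply Lemma~\ref{lem:engine} to the cycle space. As long as $\bar c$ vanishes on $A$, the set $A$ lies in the forest.

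Let $\D=\sum_S|b(S)|$, summed over the components $S$ of $A$. If $\D=0$, the unique way to route $b$ on $A$ is $f^*$. An integral optimal potential then follows from \cite{CKL22} on the residual graph, whose costs are small integers.

If $\D>0$, start a phase that lasts until this sum is at most $\D/2$. For each component $S$ without the root, choose an edge from the root into $S$, and let its entry in $p$ be $\Lambda b(S)/\D$ rounded toward zero. All other entries are zero. Let $x^*=\Lambda f^*/\D$.

Outside $A$, define $z$ as $x^*$ minus the rounding errors on the chosen edges. Then $B^T(z-p)$ sums to zero on each component, so we can define $z$ on $A$ to make $z-p$ a circulation. Since the support is a forest, $f^*_e\le\D$ outside $A$, which gives $\|z\|_1\le U\Lambda$. While the phase lasts, $2\sum_{e\notin A}f^*_e\ge\sum_S|b(S)|\ge\D/2$. This proves \eqref{eq:promise}.

A component has a nonzero entry in $p$ only if $\D/\Lambda\le|b(S)|\le\D$, which holds in $O(\log m)$ phases. Only $O(m)$ components ever exist, so $N=\Ot(m)$. A heap and a union-find structure produce the vectors $p$.
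\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}(b)]
Label the $k\ge1$ edges of nonzero cost priced and the others free. Let $n$ be the number of vertices. Add a root of demand $-n$ with a free edge to every vertex, and replace $b_v$ by $(n+1)b_v+1$.

An optimal potential of the new instance is optimal for the old one. Indeed, a set $S$ entered by no old edge of slack zero has $(n+1)b(S)+|S|\le n$, so $b(S)\le0$ by integrality. Also, every nonempty proper subset now has nonzero demand. Hence a basic optimal flow $f^*$ is supported on a spanning tree.

Apply Lemma~\ref{lem:engine} to the cut space with $\bar c=f^*$. The known vector is the signed flow that routes the demands on the root edges. As long as $f^*$ vanishes on $A$, the edges outside $A$ include the spanning tree. Call the components of the free edges outside $A$ \emph{classes}, and maintain them by \cite{HLT01}. By connectivity there are at most $k+1$ classes. A phase ends when a class splits or a priced edge joins $A$, so there are $O(k)$ phases.

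At the start of a phase, choose a spanning tree of priced edges on the classes. Find the potential $y$ that is constant on each class and gives these edges slack zero. This takes time $\Ot(k)$. Let $\lambda=\max_{e\notin A}|s_e(y)|$, and let $y^*$ be an optimal potential. Along the support of $f^*$, the difference $y^*-y$ changes by at most $\lambda$ per edge. If $\lambda=0$, then $y$ is optimal and we stop.

Otherwise let $p$ be zero on $A$, and elsewhere let it be $\Lambda s(y)/\lambda$ rounded toward zero. It has at most $k$ nonzeros. Set
\[
x^*=\Lambda s(y^*)/\lambda,\qquad z=p-\Lambda B(y^*-y)/\lambda .
\]
The first three conditions of \eqref{eq:promise} are immediate. While the phase lasts, the priced edge attaining $\lambda$ closes an undirected cycle outside $A$ with the chosen tree edges and free edges. This cycle has absolute cost $\lambda$, so its slacks under $y^*$ sum to at least $\lambda$. That is the fourth condition. Lemma~\ref{lem:engine} with $N=O(k^2)$ finishes the proof.
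\end{proof}

\end{document}
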